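# Online Bisection Has Randomized Competitive Ratio $n^{1/2+o(1)}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** In online bisection, an algorithm keeps $n$ elements in two clusters of size $n/2$. It pays one unit for each requested pair that is split between the clusters and one unit for each element it moves. The best known bounds on the randomized competitive ratio have been $\Omega(\log n)$ and $O(n^{7/4}\log^{1/4}n)$. We determine this ratio up to a subpolynomial factor: it equals $\sqrt n\cdot 2^{\pm O(\sqrt{\log n\log\log n})}$. The upper bound holds for arbitrary request sequences and uses no resource augmentation. We also raise the deterministic lower bound from $\Omega(n)$ to $\Omega((n/\log n)^{3/2})$.

## 1 Introduction

Minimum bisection asks for a split of a graph into two equal halves with few edges between them. In its online version, introduced by Avin et al. [1], edges arrive one at a time as communication requests, and the split may be revised at a price. A typical application is the placement of virtual machines on two servers, where both remote communication and migration consume bandwidth. An online algorithm is compared with an optimal offline solution, which may also change its partition over time.

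### 1.1 Previous results

Avin et al. [1] gave a deterministic $O(n^2)$-competitive algorithm. Bienkowski and Schmid [6] were the first to go below this bound. Their randomized algorithm achieves $\tilde O(n^{23/12})$ in the conference version of their paper and $O(n^{7/4}\log^{1/4}n)$ in the full version. The known lower bounds are $\Omega(n)$ for deterministic algorithms [2] and $\Omega(\log n)$ for randomized ones [10].

### 1.2 Our contribution

Throughout the paper, logarithms are binary, $n$ is sufficiently large, and
$$b=2^{\lceil\sqrt{\log n\,\log\log n}\,\rceil}=n^{o(1)}.$$

**Theorem 1.** *There is a randomized $(\sqrt n\cdot b^{O(1)})$-competitive algorithm for online bisection.*

**Theorem 2.** *Every randomized algorithm for online bisection has competitive ratio at least $\sqrt n/b^{O(1)}$.*

**Theorem 3.** *Every deterministic algorithm for online bisection has competitive ratio $\Omega((n/\log n)^{3/2})$.*

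The algorithm of Theorem 1 is obtained from the minimax theorem, and we make no claim about its running time.

### 1.3 Our algorithmic ideas

The algorithms of [1, 6] charge a whole epoch to one unit of offline cost, so their analysis cannot give a sublinear ratio. We instead assume that the input comes from a known distribution and follow the posterior distribution of a hidden offline solution.

First, we maintain groups of elements that are correlated under the posterior, so that every request falls inside a group. A group may be large only if we are nearly sure where its elements are. Ensuring this takes about $1/\sqrt n$ bits of advice per unit of offline cost, and each bit can be guessed at cost $O(n)$.

Second, we summarize each group by its contribution to the size of cluster 1. Changing this contribution costs $O(\sqrt n)$.

What remains is to maintain one number per group, with a prescribed total and few changes. We solve this problem with overhead $b^{O(1)}$. The main step shows that polylogarithmic advice halves the distance to some hidden solution, even if a small set of coordinates must stay untouched.

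### 1.4 Related work

With clusters enlarged by a constant factor, Rajaraman and Wasim [17] achieve the ratio $O(n\log n)$. Basiak et al. [5] note that nothing better was known there even with randomization. Polylogarithmic ratios with augmentation are known for ring demands [5, 14] and in learning models [10, 15].

We use several known techniques. Bienkowski and Schmid [6] already separate small components from large ones and restore balance by exchanging small components. Passing to a posterior by minimax is common in online learning [9]. The removal of advice is due to Blum and Burch [7]. We also use ball carving with exponential radii [4], matrix entropy as a potential [18], the distance ratio metric [19], mixing of past distributions [8], and correlation rounding [3, 16]. Theorem 2 relies on the local decodability of Reed–Muller codes (see [11] for this notion), and Theorem 3 averages over several offline algorithms as in [12].

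## 2 Preliminaries

Let $V$ be a set of $n$ elements, with $n$ even. A *partition* is a map $x:V\to\{0,1\}$ with exactly $n/2$ ones. It *satisfies* a request $(u,v)$ if $x(u)=x(v)$. Hamming distance is denoted by $\operatorname{dist}$.

### 2.1 Problem definition

An algorithm starts at a given partition. In each step it receives a request and pays 1 if its partition does not satisfy it. It may then change its partition, paying the distance. It is $\gamma$-competitive if, on every fixed input, its expected cost is at most $\gamma\cdot\mathrm{Opt}+\beta$, where $\beta$ depends only on $n$.

### 2.2 Phases and the hidden solution

A *chaser* sees a request, must then move to a partition satisfying it, and pays only for moves. A sequence of $H$ requests is a *phase* if there are partitions $x_1,\dots,x_H$ such that $x_t$ satisfies request $t$ and $\sum_{t\ge2}\operatorname{dist}(x_{t-1},x_t)\le n$.

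**Lemma 4.** *Suppose that for every $H$, every initial partition, and every distribution over phases of length $H$, some chaser has expected cost at most $R$. Then there is an $O(R/n)$-competitive randomized algorithm.*

*Proof.* For fixed $H$, the minimax theorem gives a randomized chaser of expected cost at most $R$ on every phase of length $H$. It also handles shorter phases, which can be padded by repeating the last request. A diagonal limit of the output probabilities gives one chaser for all lengths.

Split the input greedily into maximal phases and follow a fresh copy of this chaser in each. We pay for a request only when the chaser moves, so a phase costs at most $2R$ in expectation.

A request paid by $\mathrm{Opt}$ can be satisfied by swapping two elements and then swapping them back. A finished phase together with the next request is not a phase, so $\mathrm{Opt}$ pays more than $n/4$ on these requests. Each request is counted at most twice. ∎

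From now on we fix a distribution over phases of length $H$. For each phase we fix witnessing partitions $x_1,\dots,x_H$, called the *hidden solution*. None of our bounds depends on $H$. An algorithm knows the distribution, so it can compute conditional laws given its knowledge. Its *coins* are independent of the input.

### 2.3 Advice

Our procedures may *quit*, after which they produce no output. They may also read *advice*, which is a function of the whole input and of their coins. Once the coins are fixed, each advice string defines a deterministic online algorithm. This algorithm quits if it meets a history of probability zero.

The next two claims are standard and are proved in the appendix.

**Claim 5** (cf. [7]). *Consider finitely many deterministic online algorithms, called experts, with weights $\pi(e)>0$ of total at most 1. They have a common start and stay in a set of diameter $D$. There is a randomized online algorithm that always takes the position of an active expert and quits only when all experts have quit. If expert $e$ is active through step $t$ and has paid $C$, then the expected cost of this algorithm through step $t$ is at most $2C+2D\ln(1/\pi(e))$.*

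**Claim 6.** *Let $\mathcal G_0\subseteq\mathcal G_1\subseteq\cdots$ be $\sigma$-fields, let $I_0,I_1,\dots$ be $\{0,1\}$-valued random variables, and let $p_k=\mathbf E[I_k\mid\mathcal G_k]$. Then*
$$\mathbf E\sum_k(p_{k+1}-p_k)^2\le2+6\,\mathbf E\sum_k|I_{k+1}-I_k|.$$

### 2.4 Notation

We use the parameters
$$B=\lceil\sqrt n\rceil,\quad r=2n,\quad \eta=e^{-b^3},\quad \delta=\frac{\eta}{8n},\quad \theta=\frac{\delta}{n^3},\quad L=\Big\lceil3\log\frac1\theta\Big\rceil,\quad T=2^L .$$
Note that $L=O(b^3)$. A probability is *negligible* if it is $O(n^{-3})$. Entropy $\operatorname{Ent}$ and relative entropy $\operatorname{KL}$ are measured in nats. From $\ln z\ge1-1/z$ we get
$$(\sqrt y-\sqrt x)^2\le y\ln(y/x)-y+x\qquad(x>0,\ y\ge0).\tag{1}$$

## 3 Analysis roadmap

We state three lemmas and derive Theorem 1 from them. They are proved in Sections 4, 5 and 6.

**Definition 7.** Let $\mathcal A=\{-B,\dots,B\}\times\{0,1\}$. The *value* of a letter of $\mathcal A$ is its first entry. In a *tracking instance*, each step $t$ publicly reveals a target, a set of *allowed* letters for each coordinate $g\in[r]$, and possibly other information. A vector of $\mathcal A^r$ is *feasible* if all its letters are allowed and their values sum to the target. A *tracker* starts at a given vector $a$, outputs feasible vectors until it quits, and pays the Hamming distance it travels.

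The instance has a known distribution, which includes a hidden process $y(t)\in(\mathcal A\cup\{\bot\})^r$. This process is *alive* until some hidden time and is dead after the last step. While it is alive, all its letters other than $\bot$ are allowed, and $y(t)$ is feasible unless it contains $\bot$. If it is alive and contains $\bot$, we call it *void*.

The instance has *budget* $\kappa$ if $y$, counted from $a$, always makes at most $\kappa$ coordinate changes while alive. Its *risk* is the supremum of $\Pr[y(s)\text{ is void}]$ over public stopping times $s$.

**Lemma 8 (groups).** *There is an online procedure with advice that maintains:*

- *a default coloring $c_t:V\to\{0,1\}$, not necessarily balanced;*
- *a split of $V$ into possibly empty groups $V_1(t),\dots,V_r(t)$;*
- *a growing dictionary of at most $T^2$ vectors of $\mathbb Z^V$, closed under negation and containing the unit vectors.*

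*Let $X_g(t)=(x_t-c_t)\mathbf 1_{V_g(t)}$ and $X_g(0)=0$. Let $\|X\|$ be the least number of current dictionary vectors that sum to $X$. The procedure quits with negligible probability, and until then the following hold.*

*(a) The two elements of request $t$ lie in the same group.*

*(b) Given the knowledge after step $t$, the probability that some $X_g(t)$ has more than $B$ nonzero entries is at most $\eta/2$.*

*(c) $\mathbf E\sum_t\operatorname{dist}(c_{t-1},c_t)=O(n)$ and $\mathbf E\sum_{g,t}\|X_g(t)-X_g(t-1)\|=O(nL^7)$.*

*(d) The advice is a subset of $[nT]$ of expected size $O(n/B)$.*

**Lemma 9 (letters).** *From this procedure one can build a tracking instance online. The construction quits with negligible probability, and its hidden process is alive until the construction quits or the phase ends. This process makes $O(nL^8)$ changes in expectation. In each step it is void with conditional probability at most $\eta$. A sequence of feasible vectors with $k$ changes yields a chaser of cost at most $n+2Bk+\sum_t\operatorname{dist}(c_{t-1},c_t)$.*

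**Lemma 10 (tracking).** *Every instance with budget $\kappa\le n^2$ and risk at most $\eta$ has a randomized tracker, without advice, whose cost never exceeds $\kappa\,b^{O(1)}$. With probability at least $1/2$, it does not quit while the hidden process is alive.*

*Proof of Theorem 1.* Take the instance of Lemma 9. Choose $\kappa=\Theta(nL^8)$ so that $\kappa/2$ is at least $r$ and at least the expected number of hidden changes.

Run the tracker of Lemma 10, and whenever it quits, start a new one from the current vector. Each run uses the conditional distribution given the past. For each run, we declare the hidden process dead once it exceeds $\kappa/2$ further changes. The run then has budget $\kappa$ and risk at most $\eta$.

With conditional probability at least $1/2$, a run reaches the end of the instance or covers more than $\kappa/2$ hidden changes. The expected number of such runs is at most 2, so the expected number of all runs is at most 4. We obtain a chaser with advice, of expected cost $Bn\,b^{O(1)}$, that quits with negligible probability.

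We add a fallback chaser. It keeps a partition satisfying all requests since its last reset, moves only when necessary, and resets when no such partition exists. Between resets it moves at most $n$ times, since each further move follows a merge of two connected components of requests. Each reset certifies a hidden move. Its cost in a phase is therefore $O(n^3)$.

Apply Claim 5 with $D=n$. Give weight $1/2$ to the fallback chaser and weight $\frac14(2nT)^{-|S|}$ to the advice $S\subseteq[nT]$. The expected cost is
$$Bn\,b^{O(1)}+O(nL\cdot n/B)+O(1)=n^{3/2}\,b^{O(1)}.$$
Lemma 4 completes the proof. ∎

## 4 Maintaining the groups

### 4.1 Checkpoints

Conditionally on the requests and advice seen so far, let
$$p(u)=\Pr[x_t(u)=1],\qquad \mu(u)=\min\{p(u),1-p(u)\},\qquad d(u,v)=\Pr[x_t(u)\ne x_t(v)].$$
Step 1 is a *checkpoint*. A later step is a checkpoint if, after its request, some $p(u)$ or $d(u,v)$ differs by more than $\theta$ from its value at the end of the previous checkpoint.

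Initially $c=0$. At a checkpoint we do the following.

1. While some $u$ has $\mu(u)>0$ and more than $B$ elements $v$ satisfy $d(u,v)\le\mu(u)/4$, the advice reveals $x_t(u)$ for the first such $u$, and we update the probabilities.
2. We flip $c(u)$ for every $u$ with $\Pr[x_t(u)\ne c(u)]>3/4$. Afterwards, $\Pr[x_t(u)\ne c(u)]\le3\mu(u)$ for all $u$.

A reveal is a *surprise* if it shows the less likely value, with ties resolved in a fixed way. The advice is the set of indices of the surprising reveals. Each element is revealed at most once per checkpoint.

Denote the checkpoints by $s_0,s_1,\dots$. We quit at the end of $s_{T-1}$. If there are fewer checkpoints, we put $s_j=H$ for the missing ones, for the analysis only. Let $\mathcal G_j$ be the requests and advice known at the end of step $s_j$. Let $\mu_j,d_j$ be the values at that moment, and let $w_j=\mu_j+\delta$. Note that $|w_j(u)-w_j(v)|\le d_j(u,v)$.

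**Claim 11.** *The expected number of surprises is $O(n/B)$, and the expected number of flips of $c$ is $O(n)$. The probability of reaching checkpoint $T-1$ is negligible.*

*Proof.* Suppose that a surprise shows $x_t(u)=1$; the other case is symmetric. For more than $B$ elements $v$, the number $p(v)$ jumps from at most $5/8$ to at least $3/4$. Apply Claim 6 to each $x_t(v)$, along all requests and reveals, and sum over $v$. The sum of squared jumps has expectation $O(n)$, which gives the first bound.

Between consecutive flips of $c(v)$, the number $p(v)$ changes by more than $1/2$. Claim 6 along these flips gives the second bound.

Finally, apply Claim 6 to all $x_t(u)$ and $|x_t(u)-x_t(v)|$, along the moments just before and just after the reveals of each checkpoint. The expected number of checkpoints is $O(n^2/\theta^2)$, whereas $T\ge\theta^{-3}$. ∎

### 4.2 The posterior moves slowly

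Arrange $0,\dots,T-1$ in a tree. The parent $j^-$ of $j\ge1$ is obtained by clearing the lowest nonzero binary digit of $j$. The depth is at most $L$. The intervals $(j^-,j]$ form $L$ families, one for each length, and the intervals in each family are disjoint.

**Lemma 12.** *There are $\mathcal G_j$-measurable numbers $m_j(u)\ge0$ with $\mathbf E\sum_{j,u}m_j(u)=O(nL^4)$ and*
$$\Big|\sqrt{w_j(u)}-\sqrt{w_{j^-}(u)}\Big|\le\sqrt{m_j(u)},\qquad \Big|\sqrt{d_j(u,v)}-\sqrt{d_{j^-}(u,v)}\Big|\le\sqrt{m_j(u)}+\sqrt{m_j(v)}.$$

*Proof.* For $e\in\{0,1\}$, let $I_{j,u,e}$ indicate that $x_{s_j}(u)=e$. Define a random vector $Z$ of dimension $2nT$ by
$$Z_{0,u,e}=I_{0,u,e},\qquad Z_{j,u,e}=I_{j,u,e}-I_{j^-,u,e}.$$
A hidden move contributes at most 2 to each family of intervals, so $\|Z\|_2^2\le3nL$.

Let $a_{j,u,e}$ be the indicator vector of the triples $(i,u,e)$, where $i$ is $j$ or an ancestor of $j$. Then $\langle a_{j,u,e},Z\rangle=I_{j,u,e}$. Put
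$$\Sigma_j=\mathbf E[ZZ^{\top}\mid\mathcal G_j],\qquad \phi_j(u,e)=\Sigma_j^{1/2}a_{j,u,e},\qquad m_j(u)=\sum_e\|\phi_j(u,e)-\phi_{j^-}(u,e)\|_2^2 .$$
We have $\|\phi_j(u,e)\|_2^2=\mathbf E[I_{j,u,e}\mid\mathcal G_j]$ and $\|\phi_j(u,1)-\phi_j(v,1)\|_2^2=d_j(u,v)$. The two stated inequalities follow from the triangle inequality.

For fixed $j$, the vectors $a_{j,u,e}$ are orthogonal and have squared norm at most $L+1$. Moreover, $a_{j,u,e}-a_{j^-,u,e}$ is a unit coordinate vector. Therefore,
$$\mathbf E\sum_{j,u}m_j(u)\le2(L+1)\sum_j\mathbf E\big\|\Sigma_j^{1/2}-\Sigma_{j^-}^{1/2}\big\|_F^2+2\,\mathbf E\|Z\|_2^2.\tag{2}$$

Let $\Phi_j=\mathbf E\operatorname{tr}(\Sigma_j\ln\Sigma_j)$ and take $i<j$. The matrices form a martingale, so the range of $\Sigma_j$ lies in that of $\Sigma_i$. Sum (1) over all pairs of eigenvalues, weighted by the squared inner products of the corresponding eigenvectors. This gives
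$$\big\|\Sigma_j^{1/2}-\Sigma_i^{1/2}\big\|_F^2\le\operatorname{tr}\big(\Sigma_j\ln\Sigma_j-\Sigma_j\ln\Sigma_i-\Sigma_j+\Sigma_i\big).$$
The right side has expectation $\Phi_j-\Phi_i$. In particular, $\Phi$ is nondecreasing.

Each $\Sigma_j$ has trace at most $3nL$ and dimension $2nT$, so $|\Phi_j|=O(nL^2)$. Hence each of the $L$ families of intervals contributes $O(nL^2)$ to the sum in (2). ∎

Let $M_j(u)$ be the sum of $m_i(u)$ over the edges $\{i^-,i\}$ of the tree path between $j-1$ and $j$. Each such path has at most $L$ edges, and each edge lies on at most two paths. Thus
$$\mathbf E\sum_{j,u}M_j(u)=O(nL^4).\tag{3}$$

### 4.3 Labels

Define
$$\rho_j(u,v)=\min\Big\{1,\ \ln\Big(1+\frac{d_j(u,v)}{\min\{w_j(u),w_j(v)\}}\Big)\Big\},\qquad \ell_j(u)=\min\Big\{1,\ \frac{100L^2m_j(u)}{\min\{w_j(u),w_{j^-}(u)\}}\Big\}.$$

**Claim 13.** *Each $\rho_j$ is a pseudometric. Moreover,*
$$\rho_j(u,v)\le(1+1/L)^2\rho_{j^-}(u,v)+\ell_j(u)+\ell_j(v),$$
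*and the same holds with $\rho_j$ and $\rho_{j^-}$ exchanged.*

*Proof.* Dropping the index, suppose that $w(u)\le w(v)$. Since $w(z)\le w(u)+d(u,z)$,
$$\Big(1+\frac{d(u,z)}{w(u)}\Big)\Big(1+\frac{d(z,v)}{w(z)}\Big)\ge1+\frac{d(u,v)}{w(u)}.$$
This gives the triangle inequality.

For the second part, use primes for one of the two indices and no primes for the other. We may assume that $\ell(u)$, $\ell(v)$ and $\rho(u,v)$ are all less than 1. Then $w(u)$ and $w(v)$ are within a factor $e$ of each other. By Lemma 12, $w'\ge w/(1+1/L)$ at $u$ and at $v$, and
$$d'(u,v)\le(1+1/L)\,d(u,v)+4L\,(m(u)+m(v)).$$
Hence $d'/\min w'\le(1+1/L)^2\,d/\min w+\ell(u)+\ell(v)$. It remains to use $\ln(1+\alpha x+y)\le\alpha\ln(1+x)+y$, valid for $\alpha\ge1$ and $x,y\ge0$. ∎

**Lemma 14.** *One can assign labels $\lambda_j(u)$ online so that, for every fixed input, the following hold over the coins.*

*(a) $w_j(u)\Pr[\lambda_j(u)\ne\lambda_j(v)]=O(L)\cdot d_j(u,v)$.*

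*(b) $w_j(u)\Pr[\lambda_j(u)\ne\lambda_{j-1}(u)]=O(L^3)\cdot M_j(u)$.*

*(c) Outside a publicly visible event of negligible probability, $\lambda_j(u)=\lambda_j(v)$ always implies $d_j(u,v)\le w_j(u)/10$.*

*Proof.* Let $\alpha_j=(1+1/L)^{2\operatorname{depth}(j)}\in[1,8]$. A *center* is a pair $(i,z)$ of a tree node and an element. It receives an independent radius, exponentially distributed with rate $400L$. It also has a function $f_j$ for each $j$ in the subtree of $i$:
$$f_i(u)=\rho_i(z,u),\qquad f_j(u)=\min_v\{f_{j^-}(v)+8\ell_j(v)+\alpha_j\rho_j(v,u)\}\quad(j\ne i).$$
Each $f_j$ is $\alpha_j$-Lipschitz with respect to $\rho_j$. We claim that
$$|f_j(u)-f_{j^-}(u)|\le8\ell_j(u)\quad(j\neq i),\qquad \rho_j(u,v)\le\alpha_j\,(f_j(u)+f_j(v)).\tag{4}$$

Taking $v=u$ in the minimum gives one direction of the first inequality. For the other direction, Claim 13 gives, for every $v$,
$$f_{j^-}(u)\le f_{j^-}(v)+\alpha_j\rho_j(v,u)+8\ell_j(v)+8\ell_j(u).$$

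The second inequality holds for $j=i$. Otherwise, let $u',v'$ attain the minima for $u,v$. By Claim 13 and induction,
$$\rho_j(u',v')\le\alpha_j\big(f_{j^-}(u')+f_{j^-}(v')\big)+\ell_j(u')+\ell_j(v').$$
Adding $\rho_j(u,u')+\rho_j(v',v)$ proves (4).

Order the centers by their node and then by their element. A center *captures* $u$ at $j$ if its function $f_j$ is defined and $f_j(u)$ is at most its radius. Let $\lambda_j(u)$ be the first center that captures $u$ at $j$. One exists, namely $(j,u)$.

Condition on the first center that captures $u$ or $v$ at $j$. By memorylessness, it fails to capture both with probability at most $400L\,|f_j(u)-f_j(v)|=O(L)\rho_j(u,v)$. If $d_j(u,v)<w_j(u)/2$, this gives (a). Otherwise (a) is trivial.

The same argument and (4) give $\Pr[\lambda_j(u)\ne\lambda_{j^-}(u)]=O(L)\ell_j(u)$, because the centers of node $j$ come after those of its ancestors. If $w_j(u)\le4LM_j(u)$, then (b) is trivial. Otherwise, Lemma 12 and the Cauchy–Schwarz inequality show that all weights of $u$ on the path from $j-1$ to $j$ are at least $w_j(u)/4$. Summing along this path gives (b).

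With probability at least $1-nTe^{-2L}$, all radii are at most $1/200$. By (4), equal labels then imply $\rho_j(u,v)\le0.08$, which gives (c). ∎

We quit if the event in (c) occurs. The radii do not affect any conditional law of the hidden solution.

### 4.4 Proof of Lemma 8

At checkpoint $j$, the groups are the classes of $\lambda_j$. A label keeps its index in $[r]$ while it remains in use. A new label takes an index that was unused at the previous checkpoint. The request of a checkpoint has $d_j=0$, so it lies inside a group.

Call the steps between checkpoint $j$ and the next one, or the end of the phase, *interval $j$*. A *bundle* is a connected component of the graph of pairs with $d_j(u,v)\le\theta$. Each request of the interval lies in a bundle, because its current value of $d$ is zero.

If a request $(u,v)$ joins two groups, let $S$ be the intersection of its bundle with the group of $u$. We move the *piece* $S$ to the group of $v$, and we add $\pm c\mathbf 1_S$ and $\pm(1-c)\mathbf 1_S$ to the dictionary. There are at most $n$ such moves per interval, so the dictionary has at most $T^2$ vectors. This ensures (a). Claim 11 gives (d) and the first part of (c).

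**Proof of (b).** Each element of a group is within $d_j$-distance $n\theta$ of an element that originally had the label of that group. So any two elements $u,v$ of a group satisfy $d_j(u,v)\le w_j(u)/10+3n\theta$.

If a group contains an element $u$ with $\mu_j(u)\ge\delta$, this bound is at most $\mu_j(u)/4$. The rule for reveals then shows that the group has at most $B$ elements. In any other group, each element differs from its default with conditional probability at most $3\delta+\theta$. A union bound gives $4n\delta=\eta/2$.

**Proof of (c).** First ignore the piece moves. A hidden move or a flip of $c$ then costs one unit vector. A change of label at checkpoint $j$ costs two unit vectors if $x_{s_j}(u)\ne c(u)$, and nothing otherwise. This event has conditional probability at most $3w_j(u)$. By Lemma 14(b) and (3), the total expected cost is $O(nL^7)$.

Now consider the difference that the piece moves make to the vectors $X_g$. It changes at piece moves, and by at most two unit vectors per hidden move. It returns to zero at each checkpoint, at a cost no larger than the cost accumulated during the interval. It therefore suffices to bound the piece moves themselves.

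Within a bundle, the weights $w_j$ agree up to a factor 2. We claim that a move in the bundle of $u$ has conditional expected cost $O(w_j(u))$.

- The hidden partition is nonconstant on the bundle with probability at most $2n\theta$. The cost is then at most $2n$, which contributes at most $\delta$.
- Otherwise the cost is at most 2, and it is zero unless $x_t\ne c$ somewhere on the piece. If $c$ is constant on the bundle, this has probability $O(w_j(u))$. If it is not, two elements at distance at most $\theta$ have different defaults, and then $w_j=\Omega(1)$ on the bundle.

To count the moves, form a graph on the pairs $(u,t)$ with $s_j\le t\le s_{j+1}$. Join $(u,t)$ to $(u,t+1)$, and join $(u,t)$ to $(v,t)$ if $(u,v)$ is the request of a step $t$ of the interval. Color $(u,t)$ by $x_t(u)$. The number $k_j$ of bichromatic edges is the number of hidden moves in $(s_j,s_{j+1}]$.

In each component, list the vertices $(u,s_{j+1})$ in depth-first order along a spanning tree. Let $\Pi_j$ be the set of consecutive pairs of elements in these lists. It is $\mathcal G_{j+1}$-measurable, each element is in at most two pairs, and $x_{s_{j+1}}$ splits at most $2k_j$ pairs. By Lemma 12,
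$$d_j(u,v)\le3\big(d_{j+1}(u,v)+LM_{j+1}(u)+LM_{j+1}(v)\big).$$
Together with (3), this gives $\mathbf E\sum_j\sum_{(u,v)\in\Pi_j}d_j(u,v)=O(nL^5)$.

The pairs of $\Pi_j$ connect the same elements as the requests of the interval. Each piece move merges two classes of labels within a bundle. Hence the number of moves in a bundle is at most the number of its pairs in $\Pi_j$ with different labels. Since $\Pi_j$ does not depend on the radii, Lemma 14(a) bounds the total expected cost by $O(nL^6)$. ∎

## 5 From groups to letters

In this section we prove Lemma 9. Fix a coordinate $g$. A *state* is a vector $X\in\mathbb Z^V$, and its *value* is the sum of its entries. A state is *valid* in step $t$ if:

- it has at most $B$ nonzero entries, all in $V_g(t)$;
- $c_t+X$ is $\{0,1\}$-valued;
- $c_t+X$ satisfies request $t$, whenever this request lies in $V_g(t)$.

The hidden state $X_g(t)$ is valid exactly when it has at most $B$ nonzero entries.

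### 5.1 Representatives

For each value $i\in\{-B,\dots,B\}$ we keep a measure $\pi_i$ on states, initially zero. Let $\pi_i^\circ$ be its restriction to the states that have been valid in every step since $\pi_i$ was created. The value $i$ is *available* if $\pi_i^\circ$ has mass at least $1/2$.

Suppose that $i$ is unavailable, although with conditional probability more than $\eta/n^3$ the hidden state is valid and has value $i$. We then *renew* $i$. With $\beta=T^{-3}$, the new $\pi_i$ is the probability distribution on valid states of value $i$ proportional to
$$\pi_i^\circ(X)+\sum_{\pi}\sum_{X'}\pi(X')\,\beta^{1+\|X-X'\|}.\tag{5}$$
Here $\pi$ ranges over the point mass at 0 and all distributions created for coordinate $g$ in earlier steps. We quit if the number of renewals reaches $T$.

The dictionary has at most $T^2$ vectors, so the second term of (5) has total mass at most $2T\beta\le1/4$. The normalizing constant is therefore at most $3/4$.

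Each available value has a *representative* state. It is drawn from the normalized $\pi_i^\circ$ at a renewal, and again whenever the previous representative becomes invalid. Each draw lasts until $i$ becomes unavailable with probability at least $1/2$. So each distribution gives rise to at most two draws in expectation.

The allowed letters are the pairs $(i,e)$, where $i$ is available and $e$ is the parity of the number of draws made for $i$ so far. The target is $n/2-\sum_uc_t(u)$.

Given a feasible vector, add the corresponding representatives to $c_t$. The result is a partition, and by Lemma 8(a) it satisfies the request. A representative in use cannot change unless its letter changes, and each change moves at most $2B$ elements. This proves the bound on the cost of the chaser.

### 5.2 The hidden letters

If $X_g(t)$ is valid and its value is available, let $y_g(t)$ be the allowed letter with this value. Otherwise let $y_g(t)=\bot$. If no $\bot$ occurs, the vector is feasible. The conditional probability of a $\bot$ is at most $\eta/2+r(2B+1)\eta/n^3\le\eta$.

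Let $E_g=\sum_t\|X_g(t)-X_g(t-1)\|$. Call a renewal of $i$ *relevant* if the hidden state is valid and has value $i$ at that time. We follow the mass that the new distribution gives to the hidden state, from one relevant renewal to the next.

- If the hidden state has not changed in between, the first term of (5) shows that this mass grows by a factor of at least $4/3$.
- If it has changed at total cost $k\ge1$, the second term shows that the mass is multiplied by at least $\beta^{2k}$.

At the first relevant renewal the mass is at least $\beta^{1+k}$, where $k$ is the cost so far. The mass never exceeds 1, so there are $O(L(1+E_g))$ relevant renewals.

Each renewal is relevant with conditional probability more than $\eta/n^3$. By Lemma 8(c), the expected total number of renewals is $O(n^4L^8/\eta)$. Hence we quit with negligible probability.

Finally, cut time at each change of $X_g$ and at each relevant renewal. These cuts do not depend on the draws of representatives. Within one part, $y_g$ changes only at the draws from a single distribution, and at most once more when it becomes $\bot$. So $y_g$ makes $O(L(1+\mathbf E E_g))$ changes in expectation. Summing over $g$ gives $O(nL^8)$. ∎

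## 6 Tracking

Let $\Lambda=\lceil\log n\rceil$, $K=\Lambda^2$ and $P=\Lambda^{17}$.

### 6.1 Halving the distance

Consider an integer matrix with rows $0,\dots,K$ and $m$ columns. A *selection* picks one entry in each column. The *defect* of the matrix is the least number of entries outside row 1 in a selection whose sum equals the sum of row 0.

**Claim 15.** *Suppose that the entries are independent and identically distributed within each column, that the columns are independent, and that the sums of selections take at most $n^2$ values. Then the expected defect is at most $m/(K+1)+\sqrt{m\ln n}$.*

*Proof.* Fix the matrix and take independent uniform selections $\sigma,\sigma'$. Let $F$ be the set of selections with the same sum as $\sigma$, and let $\nu$ be its density. Then $\mathbf E\ln(1/\nu)\le2\ln n$.

McDiarmid's inequality [13] states that a function $f$ of $m$ independent variables that is 1-Lipschitz in Hamming distance satisfies $\Pr[f\le\mathbf Ef-t]\le e^{-2t^2/m}$. For $f=\operatorname{dist}(\cdot,F)$ and $t=\mathbf Ef$, it gives $\mathbf Ef\le\sqrt{(m/2)\ln(1/\nu)}$. Averaging over $\sigma$ yields $\mathbf E\operatorname{dist}(\sigma',F)\le\sqrt{m\ln n}$.

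Wherever $\sigma'$ agrees with $\sigma$, redraw it among the other rows, and call the result $\sigma''$. This changes $m/(K+1)$ entries in expectation. Permute each column so that $\sigma$ becomes row 0 and $\sigma''$ becomes row 1. The permuted matrix has the original distribution, and its defect is $\operatorname{dist}(\sigma'',F)$. ∎

**Lemma 16.** *Let $a\in\mathcal A^r$ and $P\le k\le r$. Let $y\in\mathcal A^r$ be random with $\operatorname{dist}(a,y)\le k$. Using coins, one can define a sketch of $y$ with at most $P$ bits. From the sketch and fresh coins, one can then draw a pool $z^1,\dots,z^K\in\mathcal A^r$ with the following properties.*

*(a) Given the sketch and the earlier coins, each entry $z^i_g$ has the conditional law of $y_g$.*

*(b) For every random set $W\subseteq[r]$, however correlated, there is a random vector $y'$ with the same total value as $y$. It agrees with $y$ on $W$, has $y'_g\in\{y_g,z^1_g,\dots,z^K_g\}$ for all $g$, and satisfies*
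$$\mathbf E\operatorname{dist}(y',z^1)\le k/2+P\,\mathbf E|W|.$$

*Proof.* Hash the coordinates independently and uniformly into $k$ buckets. Let $S_j$ be the total value of $y$ in bucket $j$. Any sum of at most $r$ values lies in a fixed range of at most $n^2$ integers. Put
$$h_i=\operatorname{Ent}(S_{i+1}\mid S_1,\dots,S_i,\text{hash}).$$
By the symmetry of the buckets, $2\ln n\ge h_0\ge h_1\ge\cdots\ge0$. Let $m=\Lambda^5$. There is an $i\le\Lambda^{15}$ with $h_i-h_{i+m}\le2\ln n/\Lambda^{10}$. The sketch is $(S_1,\dots,S_i)$.

For each pool vector and each bucket, draw the restriction to that bucket independently from the conditional law of the restriction of $y$. This gives (a).

Split the buckets after the $i$-th into *chunks* of $m$ buckets, leaving fewer than $m$ over. For a chunk, compare the conditional joint law of its bucket sums with the product of their marginals. The expected relative entropy is
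$$mh_i-(h_i+\dots+h_{i+m-1})\le2m\ln n/\Lambda^{10}.$$
By Pinsker's inequality, the expected total variation distance is at most $\Lambda^{-2}$.

Form the matrix of bucket sums of the chunk, with $y$ in row 0 and the pool in the other rows. By Claim 15 and the preceding bound, its expected defect is at most $3m/\Lambda^2$.

On each chunk disjoint from $W$, let $y'$ copy the buckets of a selection attaining the defect. Everywhere else let $y'=y$. The total value is preserved. The expected number of buckets in which $y'$ differs from $z^1$ is at most
$$3k/\Lambda^2+2\Lambda^{15}+m\,\mathbf E|W|.$$

Except with probability at most $(K+1)k/\Lambda!=n^{-\omega(1)}$, each of $y,z^1,\dots,z^K$ differs from $a$ in at most $\Lambda$ coordinates of every bucket. Multiplying the last display by $2\Lambda$ proves (b). ∎

### 6.2 Definition of the tracker

Let $A=\exp(b^2\log^2n)$. By induction on $h\ge1$, up to the first $h$ with $b^h\ge n^2$, we construct for every instance with budget $\kappa=b^h$ a tracker such that:

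- it stays within distance $31\kappa$ of its start $a$, and its cost never exceeds a number $C_h$;
- if the risk is at most $A^{-2h}$, then with probability at least $1/2$ it does not quit while $y$ is alive.

We first construct a tracker with advice. It will use at most $A$ advice strings. Once the coins and the advice string are fixed, the steps at which it acts are public stopping times. A union bound over the strings therefore gives the following fact.

> $(\ast)$ At a stopping time of the tracker with advice, $y$ is void with probability at most $A$ times the risk.

**The case $h=1$.** In the first step, and whenever the current vector is infeasible, the advice gives $y(s)$ or says that $y$ is dead or void. In the latter case we quit. Each new vector after the first certifies a hidden change, so we allow at most $b+1$ vectors. There are $n^{O(b^2)}\le A$ advice strings, and the cost is $O(b^2)$. By $(\ast)$, we quit while $y$ is alive with probability at most $(b+2)/A$.

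**The case $h\ge2$.** Put
$$\kappa'=\kappa/b,\qquad \Delta=\kappa'/P^3,\qquad q=\lceil\log b\rceil+6,\qquad J=30\,bP^4.$$
The tracker works in at most $J$ *windows*. Before each window, and after the last one, the advice tells us whether $y$ is dead, void, or neither. In the first two cases we quit.

Consider a window that starts in step $s$, and let $Y=y(s)$. Let $\mathrm{Bad}_g(t)$ be the set of letters that are disallowed at $g$ in some step of $[s,t]$. Let $t_0$ be the first step at which $y$ is dead or has made more than $\Delta$ changes since step $s$. Let $U$ be the set of coordinates that change after $s$ and before $t_0$.

Put $a^0=a$ and $y^0=Y$. For $i=0,\dots,q-1$, do the following. The objects $t_i$, $U$, $W_i$ and $y^i$ are hidden from the tracker.

1. The advice gives $k_i=\operatorname{dist}(a^i,y^i)$. If $k_i<P$, carry $a^i,y^i,t_i$ over unchanged and skip the remaining items.
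2. Apply Lemma 16 to $a^i$, $k_i$ and the conditional law of $y^i$. The advice gives the sketch. Let $\pi^i_g$ be the conditional law of $Y_g$ at this moment. Draw the pool and set $a^{i+1}=z^1$.
3. Let $t_{i+1}$ be the minimum of $t_i$ and the first $t$ with $\sum_g\pi^i_g(\mathrm{Bad}_g(t))>\Delta$.
4. Let $W_i$ consist of $U$ and all $g$ at which some pool drawn so far in this window has an entry in $\mathrm{Bad}_g(t_{i+1}-1)$. Let $y^{i+1}$ be the vector of Lemma 16(b) for $W_i$.

The advice then gives $k_q=\operatorname{dist}(a^q,y^q)$. If $k_q>\kappa'/2$ or $\operatorname{dist}(a^q,a)>30\kappa$, the window ends immediately.

Otherwise we form a *subinstance*. It has start $a^q$ and is conditioned on our current knowledge. Its hidden process equals $y_g(t)$ for $g\in U$ and $y^q_g$ for $g\notin U$, and is alive for $s\le t<t_q$. We run the tracker of level $h-1$ on it, and the window ends when that tracker quits. The next window starts in the step $s^+$ in which this one ends.

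The subinstance is legitimate. Indeed, $y^q$ has the same total value as $Y$ and agrees with it on $U$. By induction on $i$, its other letters are allowed throughout $[s,t_q)$. The budget is at most $\kappa'/2+\Delta\le\kappa'$. The new process is void only when $y$ is void.

Each window reads $\log^{O(1)}n$ bits, so there are at most $A$ advice strings. All positions are within $30\kappa+31\kappa'\le31\kappa$ of $a$.

### 6.3 Bounding the number of windows

Assume that the risk is at most $A^{-2h}$. Call a window *successful* if it runs the tracker of level $h-1$ and $s^+\ge t_q$. Let $O_j$ be the event that window $j$ is started.

**Claim 17.** *Window $j$ is successful with probability at least $0.4\Pr[O_j]-1/A$.*

*Proof.* Each $y^i_g$ is either $Y_g$ or an entry of an earlier pool at $g$. By Lemma 16(a), a vector of pool $i$ shows at $g$ a given letter that no earlier pool showed there with probability at most its $\pi^i_g$-mass.

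The pool is drawn with fresh coins, and $t_{i+1}$ does not depend on them. By item 3, each pool vector therefore has, in expectation, at most $\Delta$ new entries in the sets $\mathrm{Bad}_g(t_{i+1}-1)$. Since the times $t_i$ do not increase, $\mathbf E|W_i|\le(1+qK)\Delta$.

Conditionally on the start of the window, Lemma 16 gives
$$\mathbf Ek_{i+1}\le\mathbf Ek_i/2+P\big((1+qK)\Delta+1\big).$$
As $k_0\le\kappa$ and $\kappa'\ge b$, we obtain $\mathbf Ek_q\le\kappa'/20$. By Lemma 16(a), we also have $\mathbf E\operatorname{dist}(a^q,a)\le\sum_i\mathbf Ek_i\le3\kappa$. So the subinstance is formed with conditional probability at least $0.8$.

Apply $(\ast)$ to stopping times that approach the risk of the subinstance. The expected risk of the subinstance is at most $A^{1-2h}$, so it exceeds $A^{-2(h-1)}$ with probability at most $1/A$. In the remaining cases, the induction hypothesis gives success with conditional probability at least $1/2$. ∎

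**Claim 18.** *The expected number of successful windows is at most $bP^4$.*

*Proof.* At most one window ends with $y$ dead. Consider another successful window, and let $k$ be the number of changes of $y$ in $(s,s^+]$. Since $s^+\ge t_q$,
$$\Delta<k+\sum_i\sum_g\pi^i_g(\mathrm{Bad}_g(s^+)),\tag{6}$$
where $i$ ranges over the iterations that draw a pool.

Let $\mathcal K_j$ be our knowledge just after the status advice preceding window $j$. For window $j$, let $\pi^+_g$ be the law of $Y_g$ given $\mathcal K_{j+1}$. For every set $F$ of letters, (1) gives
$$\pi^i_g(F)\le2\pi^+_g(F)+2\sum_{e\in\mathcal A}\Big(\sqrt{\pi_g^i(e)}-\sqrt{\pi_g^+(e)}\Big)^2\le2\pi^+_g(F)+2\operatorname{KL}(\pi^+_g\,\|\,\pi^i_g).\tag{7}$$

If $y$ is alive at $s^+$ and $Y_g\in\mathrm{Bad}_g(s^+)$, then coordinate $g$ has changed in the window. Both $\mathrm{Bad}_g(s^+)$ and the event of being alive are $\mathcal K_{j+1}$-measurable. So the terms $\pi^+_g(\mathrm{Bad}_g(s^+))$, summed over $g$ and over the windows that end with $y$ alive, have expectation at most $\kappa$.

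Let $\mathbf Y_g$ be the sequence of the letters $Y_g$ of all windows, padded to length $J$ by repetition. The expectation of the relative entropy in (7) is a conditional mutual information. It is at most
$$\operatorname{Ent}(\mathbf Y_g\mid\mathcal K_j)-\operatorname{Ent}(\mathbf Y_g\mid\mathcal K_{j+1}),$$
which telescopes over $j$.

Give weight $n^{-4c}$ to a sequence with $c$ changes, counted from $a_g$. The total weight is at most $(1+|\mathcal A|n^{-4})^J\le e^{n^{-2}}$. Hence $\operatorname{Ent}(\mathbf Y_g)\le4\ln n\cdot\mathbf Ec+n^{-2}$, and $\sum_g\operatorname{Ent}(\mathbf Y_g)=O(\kappa\log n)$.

Summing (6) and using (7), the expected number of successful windows is $1+O(q\kappa\log n/\Delta)\le bP^4$. ∎

### 6.4 Proof of Lemma 10

The events $O_j$ decrease with $j$. Claims 17 and 18 give $0.4J\Pr[O_J]\le bP^4+J/A$, so $\Pr[O_J]\le1/10$. By $(\ast)$, we ever quit because $y$ is void with probability at most $1/10$. Thus the tracker with advice quits while $y$ is alive with probability at most $1/5$.

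Remove the advice by Claim 5, using uniform weights and $D=62\kappa$. For $h\ge2$, every expert pays at most $J(C_{h-1}+62\kappa)$, and the advice has $J\log^{O(1)}n$ bits. Applying the claim to the last expert to quit, we see that the expected cost is at most $J(C_{h-1}+\kappa)\log^{O(1)}n$.

We quit before the cost exceeds ten times this bound. This adds at most $1/10$ to the failure probability. The case $h=1$ is treated in the same way and gives $C_1=b^{O(1)}$. This completes the induction, with
$$C_h/b^h\le\big(C_{h-1}/b^{h-1}+b\big)\log^{O(1)}n .$$

Round the given budget up to a power of $b$. Then $h=O(\log n/\log b)$, so $(\log n)^{O(h)}=b^{O(1)}$ and $C_h=\kappa\,b^{O(1)}$. Finally, $\eta\le A^{-2h}$. ∎

## 7 Lower bounds

A *test* is a split of $V$ into components. A partition *passes* it if each component lies in one cluster.

Our tests contain two *anchors* $A_0,A_1$ in different components, with $|A_0|+|A_1|>n/2$. A passing partition separates them, and we call the cluster of $A_1$ *side 1*. Naming the clusters in this way does not increase the distance between two passing partitions. The constants of Section 2.4 are not used in this section.

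### 7.1 Randomized algorithms

*Proof of Theorem 2.* We give a distribution that is hard for every deterministic algorithm.

We present a test by requesting the edges of a spanning forest of its components, $n$ times over. An algorithm either pays nothing in some repetition, and so visits a passing partition, or pays at least $n$. In the second case we add a detour of cost at most $2n$ to a passing partition. Up to a factor 3, we may therefore assume that the algorithm passes each test before it sees the next one.

Choose a prime $p\in[b,2b]$. Put
$$m=\lfloor\log_p\sqrt n\rfloor,\qquad M=\lfloor n/(8p^{m+1})\rfloor,\qquad Q=(p-1)p^m .$$
Note that $M>4p^2$. For each point of $\mathbb F_p^m$, create $p-1$ *blocks* of $M$ elements. Add $Q$ spare blocks of $M$ elements and $4p^2$ *light* elements. Split the rest equally between the anchors. A partition that keeps the blocks and anchors intact has exactly $Q$ blocks and $2p^2$ light elements on side 1.

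Let $\ell$ be a line with one point removed, and let $0\le\beta<p$. The test $(\ell,\beta)$ keeps all blocks and anchors intact and distributes the light elements as follows:

- one is attached to each of the $(p-1)^2$ blocks at the points of $\ell$;
- $p^2$ of them form $p$ components of size $p$;
- $p^2-\beta$ are attached to $A_1$, and the rest to $A_0$.

Suppose that side 1 contains $s$ blocks at the points of $\ell$ and $j$ components of size $p$. Balance requires $s+pj=p^2+\beta$. So a placement with $Q$ blocks on side 1 extends to a passing partition if and only if $s\equiv\beta\pmod p$.

The polynomials of total degree at most $p-2$ on $\mathbb F_p^m$ form a space of functions of dimension $k=\binom{m+p-2}{m}$. Fix points $a_1,\dots,a_k$ at which the values of a uniformly random such polynomial are independent and uniform. Each such polynomial sums to zero on every line, because $\sum_{t\in\mathbb F_p}t^e=0$ for $0\le e\le p-2$.

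The input consists of many independent epochs. In an epoch we draw a uniform polynomial $f$ and play $k$ rounds. In round $i$ we present the test $(\ell,\,-f(a_i)\bmod p)$ for each of the $D=(p^m-1)/(p-1)$ lines through $a_i$, with $a_i$ removed.

An offline algorithm puts $f(z)$ blocks of each point $z$ on side 1 and completes their number to $Q$ with spare blocks. It then passes all tests of the epoch by moving only light elements. Its cost per epoch is at most $n+4p^2kD$.

The online partition before round $i$ is independent of $f(a_i)$. So each punctured line forces a move of one of its blocks with probability $1-1/p$. These lines are disjoint. Hence every round except the very first costs at least $DM/2$ in expectation.

Since $DM=\Omega(n/p^2)$, the ratio is
$$\Omega\Big(\frac{kDM}{n+p^2kD}\Big)=\Omega\Big(\frac{\min\{k,M\}}{p^2}\Big).$$
Finally, $M\ge\sqrt n/(16p)$ and $k\ge(p-1)^m/m!\ge\sqrt n/(p\,(2m)^m)$. As $(2m)^m\le(\log n)^{\log n/\log b}\le b$, the theorem follows. ∎

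### 7.2 Deterministic algorithms

*Proof of Theorem 3.* Let $M=\lfloor n/(10\log n)\rfloor$, and let $N=2^d$ be the largest power of two with $3N^2\le M$. We create:

- *data blocks* of sizes $M+2^i$ for $0\le i<d$, and $d$ spare blocks of size $M$;
- *cores* $K_j$ of size $2N-j-1$ for $0\le j<N$;
- a pool of $2M$ elements;
- an anchor $A_1$ of size $n/2-dM-2N$, and an anchor $A_0$ containing the rest.

We use $N$ offline algorithms. On side 1, algorithm $j$ keeps $A_1$, the data blocks given by the binary digits of $j$, enough spare blocks to have $d$ blocks in total, the core $K_j$, and one pool element $e_j$. The elements $e_j$ are distinct.

The components of test $G_j$ are $A_1$, the blocks, $K_j$, the sets $K_i\cup\{e_i\}$ for $i\ne j$, and $A_0$ together with all other pool elements. We fix a spanning forest in which these other pool elements are leaves attached to $A_0$.

Consider a partition passing $G_j$, and let $j'$ be the number encoded by its data blocks on side 1. Since $2N^2+N<M$, side 1 contains exactly $d$ blocks, and its core components have total size $2N-j'$. No core component has size $2N-j$, and any two have total size more than $2N$. Hence $j'\ne j$.

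The input consists of stages, the first of which has index 0. In a stage with index $j$, we repeatedly request an edge of the forest of $G_j$ that the online algorithm currently cuts. The stage ends in one of two ways.

- If the algorithm passes $G_j$, the next stage has the index $j'$ encoded by its data blocks.
- Otherwise the stage ends after $M$ requests, and the next stage has index $j$ again.

A stage of the second kind costs $M$ for its requests. Between consecutive endings of the first kind, the set of data blocks on side 1 changes, which costs at least $M$ in moves. So $S$ stages cost at least $(S-1)M$.

In a stage with index $j$, every offline algorithm $i\ne j$ pays nothing. Just before the stage, algorithm $j$ replaces $e_j$ by a pool element that differs from the other $e_i$ and is not requested in the stage. Such an element exists because $2M>M+N$. This costs at most 2.

One of the offline algorithms therefore pays at most $2S/N+O(n)$. The competitive ratio is at least $NM/2=\Omega((n/\log n)^{3/2})$. ∎

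## 8 Final remarks

Theorems 1 and 2 fix the exponent of the randomized competitive ratio at $1/2$. They leave a gap of $2^{O(\sqrt{\log n\log\log n})}$. In the upper bound, this factor comes from the recursion of Section 6. In the lower bound, it comes from the parameters of Reed–Muller codes.

We do not improve the deterministic upper bound, so the deterministic ratio lies between $\Omega((n/\log n)^{3/2})$ and $O(n^2)$. We also do not know how to achieve the ratio of Theorem 1 in polynomial time.

## A Proof of Claim 5

Let $\omega_t(e)=\pi(e)\exp(-C_t(e)/D)$, where $C_t(e)$ is the cost of $e$ through step $t$. Let $\omega_t(e)=0$ once $e$ has quit, and let $W_t=\sum_e\omega_t(e)$.

We follow an expert distributed as $\omega_t/W_t$. In step $t$, we keep the current expert $e$ with probability $\omega_t(e)/\omega_{t-1}(e)$. Otherwise we draw a new one from $\omega_t/W_t$, paying at most $D$. This preserves the required distribution.

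If $e$ pays $c$ in this step, keeping it contributes $c\,e^{-c/D}\le D(1-e^{-c/D})$ to our expected cost. The expected cost of the step is thus at most $2D(1-W_t/W_{t-1})\le2D\ln(W_{t-1}/W_t)$. Summing over the steps and using $W_0\le1$ and $W_t\ge\omega_t(e)$ proves the claim. ∎

## B Proof of Claim 6

Let $q_k=\mathbf E[I_k\mid\mathcal G_{k+1}]$ and $\varepsilon_k=\mathbf E|I_{k+1}-I_k|$. Then $\mathbf E|p_{k+1}-q_k|\le\varepsilon_k$, and
$$\mathbf E(q_k-p_k)^2=\mathbf E(q_k^2-p_k^2)\le\mathbf E(p_{k+1}^2-p_k^2)+2\varepsilon_k .$$
Therefore $\mathbf E(p_{k+1}-p_k)^2\le2\,\mathbf E(p_{k+1}^2-p_k^2)+6\varepsilon_k$, and the first term telescopes. ∎

## References

1. C. Avin, A. Loukas, M. Pacut, S. Schmid. Online balanced repartitioning. DISC 2016.
2. C. Avin, M. Bienkowski, A. Loukas, M. Pacut, S. Schmid. Dynamic balanced graph partitioning. SIAM J. Discrete Math., 2020.
3. B. Barak, P. Raghavendra, D. Steurer. Rounding semidefinite programming hierarchies via global correlation. FOCS 2011.
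4. Y. Bartal. Probabilistic approximation of metric spaces and its algorithmic applications. FOCS 1996.
5. M. Basiak, M. Bienkowski, G. Even, A. Tatarczuk. Online bisection with ring demands. SIROCCO 2026. arXiv:2602.10337.
6. M. Bienkowski, S. Schmid. An improved subquadratic bound for online bisection. arXiv:2305.01420. Preliminary version in STACS 2024.
7. A. Blum, C. Burch. On-line learning and the metrical task system problem. Machine Learning, 2000.
8. O. Bousquet, M. Warmuth. Tracking a small set of experts by mixing past posteriors. JMLR, 2002.
9. S. Bubeck, O. Dekel, T. Koren, Y. Peres. Bandit convex optimization: $\sqrt T$ regret in one dimension. COLT 2015.
10. M. Henzinger, S. Neumann, H. Räcke, S. Schmid. Tight bounds for online graph partitioning. SODA 2021.
11. J. Katz, L. Trevisan. On the efficiency of local decoding procedures for error-correcting codes. STOC 2000.
12. M. Manasse, L. McGeoch, D. Sleator. Competitive algorithms for server problems. J. Algorithms, 1990.
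13. C. McDiarmid. On the method of bounded differences. Surveys in Combinatorics, 1989.
14. H. Räcke, S. Schmid, R. Zabrodin. Polylog-competitive algorithms for dynamic balanced graph partitioning for ring demands. SPAA 2023.
15. H. Räcke, S. Schmid, R. Zabrodin. Tight bounds for online balanced partitioning in the generalized learning model. arXiv:2410.17777.
16. P. Raghavendra, N. Tan. Approximating CSPs with global cardinality constraints using SDP hierarchies. SODA 2012.
17. R. Rajaraman, O. Wasim. Improved bounds for online balanced graph re-partitioning. ESA 2022.
18. M. Warmuth, D. Kuzmin. Randomized online PCA algorithms with regret bounds that are logarithmic in the dimension. JMLR, 2008.
19. M. Vuorinen. Conformal Geometry and Quasiregular Mappings. Springer, 1988.
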